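\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\title[Weak relative minima in Plateau's problem]{Branch points and weak relative minima \\ in Plateau's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a minimal disk spanning a smooth Jordan curve in $\R^3$ is immersed up to the boundary if it is a relative minimum of area, or of Dirichlet energy, in the $C^\infty$ topology.

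For real analytic curves and the $C^0$ topology this is classical. Beeson recorded the passage from $C^0$ to $C^n$ as an open problem. We solve it for every $n$, and without analyticity.

The proof moves a boundary branch point into the interior while controlling the boundary parametrization. When the sheets have contact of infinite order, it rests on (1) a Harnack inequality for the energy as a function of the new branch point and (2) a quadratic majorant for the area of two graphs.
\end{abstract}

\maketitle

\small
\tableofcontents
\normalsize

\section{Introduction and statements of results}

\subsection{Plateau's problem and Osserman's surgery}

Let $\Gamma\subset\R^3$ be a smooth Jordan curve, i.e.~the image of a $C^\infty$ embedding of the circle, and let $\D$ be the unit disk. A map $Y\in C^0(\overline\D,\R^3)\cap H^1$ \emph{spans} $\Gamma$ if it sends $\partial\D$ homeomorphically onto $\Gamma$. Its area and its Dirichlet energy satisfy
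\[
\cA(Y)=\int_\D|\partial_1Y\times\partial_2Y|\ \le\ \cD(Y)=\frac12\int_\D|\nabla Y|^2,
\]
with equality for conformal $Y$. A \emph{minimal disk} is a conformal harmonic map $X$ spanning $\Gamma$. We use the following standard facts \cite[Ch.~2]{DHT}.
\begin{itemize}
\item $X=\re F$, where $F\in C^\infty(\overline\D,\C^3)$ is holomorphic in $\D$ and $F'\cdot F'=0$ for the complex bilinear product.
\item Every zero of $F'$ in $\overline\D$ has finite order.
\end{itemize}
A zero of $F'$ of order $m-1$ is a \emph{branch point} of multiplicity $m$.

Osserman's method for excluding branch points is to cut the surface along a line of self-intersection, to reglue it crosswise, and to round off the crease. It began the regularity theory of absolute minima.

\begin{theorem}[\cite{Os, Alt, Gu, GL}] \label{t:abs}
A minimal disk of least area has no interior branch points. If $\Gamma$ is real analytic, it has no boundary branch points either.
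\end{theorem}

White \cite{Wh} extended the boundary statement to all codimensions. For smooth $\Gamma$ the sheets at a boundary branch point may have contact of infinite order, as in Gulliver's example \cite{Gu2}, and this case stayed open for decades. Gao has recently proved that least area disks spanning regular $C^{1,\alpha}$ curves are immersed up to the boundary (we quote this from \cite[\S 1]{LW}; see also Guo \cite{Guo}). Neither work is used below.

\subsection{Weak relative minima}

A soap film need only minimize area among nearby surfaces. The finer the topology which defines ``nearby'', the less this says.

\begin{definition}
Let $0\le n\le\infty$. A minimal disk $X$ is a \emph{$C^n$ relative minimum} of area if $\cA(Y)\ge\cA(X)$ for all smooth $Y$ spanning $\Gamma$ in some $C^n(\overline\D)$ neighborhood of $X$. For $n=\infty$ we call it a \emph{weak relative minimum}. The same terms are used for $\cD$.
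\end{definition}

\begin{theorem}[{see \cite[\S 3.6]{Be2}}] \label{t:C0}
If $\Gamma$ is real analytic, a $C^0$ relative minimum of area has no branch points in $\overline\D$.
\end{theorem}

The surfaces produced by surgery are not close to $X$ in $C^n$ for large $n$. Beeson \cite[\S 3.6]{Be2} states the resulting problem as open:
\medskip

\centerline{\emph{Does Theorem \ref{t:C0} hold for $C^n$ relative minima?}}
\medskip

For interior branch points and $n=1$ the answer is yes \cite{Be1}. Wienholtz \cite{Wi} and Tromba \cite{Tr} looked for smooth variations which lower the energy. Tromba's computation of higher derivatives of $\cD$ handles most interior branch points. The difficult ones are the \emph{exceptional} ones, where $m$ divides the vanishing order of the height over the tangent plane. Some of these still required a local argument, so that the general interior statement remained at $n=1$; see the account in \cite{Be2}.

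\subsection{Summary of results}

The answer is affirmative for all $n$ and all smooth curves.

\begin{theorem} \label{t:main}
Let $X$ be a minimal disk spanning a smooth Jordan curve $\Gamma\subset\R^3$. If $X$ has a branch point in $\overline\D$, then there are smooth harmonic maps $X_j$ spanning $\Gamma$ with
\[
X_j\to X\ \text{ in } C^\infty(\overline\D),\qquad \cA(X_j)\le\cD(X_j)<\cD(X)=\cA(X).
\]
Hence every weak relative minimum of area or of energy is an immersion of $\overline\D$.
\end{theorem}

In \S\ref{ss:contact} we attach to a branch point the order $k\le\infty$ of contact between its sheets. Three cases occur:
\begin{enumerate}
\item an interior branch point, where $k$ is always finite;
\item a boundary branch point with $k<\infty$;
\item a boundary branch point with $k=\infty$.
\end{enumerate}

For (1), a residue computation in \S\ref{ss:interior} gives a smooth variation $X_t$ which lowers the energy by a multiple of $t^{2k}$ ({\bf Theorem \ref{t:interior}}). Exceptional branch points need no separate treatment.

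For (2), in \S\ref{ss:move} we perform the surgery of \cite{Os, GL} over a holomorphic coordinate adapted to $\Gamma$. The boundary parametrization then changes little in $C^n$, and harmonic extension removes the crease ({\bf Proposition \ref{p:finite}}).

For (3), no leading term is available to locate a line of self-intersection. In \S\ref{s:flat} we let the new branch point $v$ vary. In a linear comparison problem, the change of energy $E(v)$ satisfies an elliptic equation. By Harnack's inequality it cannot be positive and vanish to infinite order, so it is negative somewhere ({\bf Proposition \ref{p:harnack}}).

\section{The holomorphic aspect}

\subsection{Contact between the sheets} \label{ss:contact}

We first observe that competitors need to be regular only along $\partial\D$.

\begin{definition}
$X$ is \emph{$n$-reducible} if there are maps $Y_j$ spanning $\Gamma$ such that $\cD(Y_j)<\cD(X)$ and $Y_j|_{\partial\D}\to X|_{\partial\D}$ in $C^n(\partial\D)$.
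\end{definition}

\begin{lemma} \label{l:reduce}
If $X$ is $n$-reducible for every $n\ge1$, then the conclusion of Theorem \ref{t:main} holds.
\end{lemma}

\begin{proof}
Write $Y_j|_{\partial\D}=\gamma\circ\varphi_j$, where $\gamma$ is a smooth regular parametrization of $\Gamma$ and $\varphi_j$ is a circle homeomorphism of class $C^n$. Replacing $Y_j$ by the harmonic extension of its boundary values does not increase $\cD$. Mollifying the lift of $\varphi_j$ to $\R$ keeps it strictly monotone, and changes it arbitrarily little in $C^n$. So we may take $Y_j$ smooth and harmonic, still with $\cD(Y_j)<\cD(X)$. Then $Y_j\to X$ in $C^{n-1}(\overline\D)$, and a diagonal sequence gives the result.
\end{proof}

Fix a branch point and a coordinate $z$ centered there. In the boundary case we let $z$ identify $\D$ with the upper half-plane. After a rigid motion and a dilation of $z$,
\[
F=(F^1,F^2,F^3)=(1,-i,0)\,z^m+O(|z|^{m+1}).
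\]
In the boundary case $\Gamma$ is then locally a smooth graph $x\mapsto\gamma(x)$ over the first axis. Since $X|_\R$ is injective, $m\ge3$ is odd.

Define a holomorphic function $\zeta=z^m+\cdots$ as follows.
\begin{itemize}
\item At an interior point, $\zeta=\frac12(F^1+iF^2)$.
\item At a boundary point, $\zeta$ is the Taylor polynomial of $X^1|_\R$ of degree $mL$, where $L$ is a large integer. It has real coefficients.
\end{itemize}
Then $s=\zeta^{1/m}=z+\cdots$ is a local coordinate. Let $\sum_{j\ge m}a_js^j$ be the Taylor series of $F$. In the boundary case the $a_j$ with $j\le mL$ do not change when $L$ is increased, and the next definition refers to these stable values.

\begin{definition}
The \emph{contact order} $k$ is the least $j$ with $m\nmid j$ and $a_j\neq0$. If there is none, $k=\infty$. For finite $k$ we put $\nu=k/m>1$, and we always take $mL\ge k$.
\end{definition}

\begin{lemma} \label{l:normal}
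If $k<\infty$, then $a_k=a\,e_3$ with $a\in\C^*$ and $e_3=(0,0,1)$. At a boundary branch point of any contact order, $X|_\R=\beta(\zeta)$ near $0$ with $\beta$ of class $C^L$.
\end{lemma}

\begin{proof}
In the boundary case $X=\gamma(X^1)=\gamma(s^m)+\rho(s)$ on the real axis, with $\rho$ smooth and $\rho=O(|s|^{mL+1})$. The function $\rho(\zeta^{1/m})$ is $C^L$, which gives the second claim. It also follows that $\re a_k=0$ if $k<\infty$.

The coefficient of $s^{m+k-2}$ in $F_s\cdot F_s=0$ gives $a_m\cdot a_k=0$, because two multiples of $m$ cannot add up to $m+k$. Thus $a_k^1-ia_k^2=0$. We also have $a_k^1+ia_k^2=0$. This holds by the choice of $\zeta$ in the interior case, and by conjugation in the boundary case.
\end{proof}

The next lemma is a form of the theorem of Gulliver--Osserman--Royden on false branch points \cite{GOR}. We include a short proof, using Alexander's theorem \cite{Al} that a rectifiable arc in $\C^3$ is polynomially convex.

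\begin{lemma} \label{l:false}
Let $U\subset\D$ be a domain and let $\tau:U\to\D$ be holomorphic with $F\circ\tau=F$. Then $\tau$ is the identity.
\end{lemma}

\begin{proof}
Otherwise the graph of $\tau$ lies in an irreducible component $Z$ of $\{F(z)=F(z')\}\subset\D\times\D$ which is a curve different from the diagonal. We regard $F$ as a map on $Z$.

Let $p\in\Gamma$ maximize $|p|$. The harmonic function $X\cdot p$ attains its maximum only at the boundary point $z_0$ with $X(z_0)=p$. By Hopf's lemma $F'(z_0)\ne0$. So $F$ is injective on $F^{-1}(O)$ for a small open neighborhood $O$ of $F(z_0)$. It follows that $F(Z)\cap O=\emptyset$, since no open part of $Z$ lies in the diagonal.

At the boundary of $Z$, all limit values of $F$ therefore lie in $F(\partial\D)\setminus O$, which is contained in a rectifiable arc. By the maximum principle $F(Z)$ lies in the polynomial hull of this arc, hence in the arc. But $F(Z)\supset F(U)$ has positive area.
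\end{proof}

In particular $k<\infty$ at an interior branch point, since otherwise $F$ would be invariant under $s\mapsto e^{2\pi i/m}s$.

\subsection{Interior branch points} \label{ss:interior}

\begin{theorem} \label{t:interior}
Suppose that $X$ has an interior branch point of contact order $k$. Then there are $\kappa>0$ and a smooth family $X_t$ of smooth harmonic maps spanning $\Gamma$, with $X_0=X$, such that for small $t$
\[
\cD(X_t)\le\cD(X)-\kappa\,t^{2k}.
\]
\end{theorem}

\begin{proof}
Fix a small $r>0$ and $\lambda\in\C^*$, and put
\[
s_t(y)=y\,(1+\lambda t^2y^{-2})^{1/m},\qquad\text{so that}\qquad s_t^m=y^m+\lambda t^2y^{m-2}.
\]
Let $U_t\subset\D$ be the region bounded by $s_t(\{|y|=r\})$. Remove $U_t$ and glue in the disk $\{|y|\le r\}$ by $s_t$. On the resulting Riemann surface $\Sigma_t$, let $Y_t$ be the continuous map which equals $X$ outside the new disk and is harmonic inside.

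Write $F\circ s_t=\sum_{j\in\mathbb Z}b_jy^j$ near $|y|=r$. By Stokes' theorem the energy of $X$ on $U_t$ is
\[
\frac1{4i}\oint\overline F\cdot dF=\frac\pi2\sum_{j\in\mathbb Z}j\,|b_j|^2r^{2j}.
\]
The energy of $Y_t$ on the new disk is $\frac\pi2\sum_{j>0}j\,|b_jr^j+\overline{b_{-j}}\,r^{-j}|^2$. Hence
\begin{equation} \label{e:diff}
\cD(Y_t)-\cD(X)=\pi\re\sum_{j>0}j\,b_j\cdot b_{-j}+\pi\sum_{j>0}j\,|b_{-j}|^2r^{-2j}.
\end{equation}

Split $F=P+\Psi$ with $P=\sum_{j<k}a_js^j$. Then $P$ is a polynomial in $s^m$, hence in $y$. A subscript $-$ will denote the part of a Laurent series with negative powers of $y$, so that $F_-=\Psi_-$. As $s_t^l$ is homogeneous of degree $l$ in $(y,t)$, we have $\Psi_-=O(t^{k+1})$ near $|y|=r$. So the last sum in \eqref{e:diff} is $O(t^{2k+2})$.

The first sum is $\frac1{2\pi i}\oint\Psi_-\cdot(dP+d\Psi)$. Cauchy's theorem, applied first in $y$ and then in $s$, gives
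\[
\oint\Psi_-\cdot dP=\oint\Psi\cdot dP=0.
\]
In $\oint\Psi_-\cdot d\Psi$, a pair of monomials $s^l,s^{l'}$ contributes a multiple of $t^{l+l'}$. By Lemma \ref{l:normal} the first sum therefore equals $a^2\lambda^kS\,t^{2k}+O(t^{2k+1})$, where
\[
S=\sum_{0\le j<k/2}(k-2j)\binom\nu j\binom\nu{k-j}.
\]
This telescopes. Indeed $T_j=j(k+1-j)\binom\nu j\binom\nu{k+1-j}$ satisfies
\[
T_{j+1}-T_j=\nu\,(k-2j)\binom\nu j\binom\nu{k-j}.
\]
Thus $S=T_{\lceil k/2\rceil}/\nu$, which is nonzero because $\nu\notin\mathbb Z$. Choose $\lambda$ with $a^2\lambda^kS<0$. Then $\cD(Y_t)\le\cD(X)-\kappa t^{2k}$.

Finally let $\chi(s)$ be a smooth cutoff, equal to $0$ for $|s|\le r/4$ and to $1$ for $|s|\ge r/2$. The map $y=s+\chi(s)(s_t^{-1}(s)-s)$ identifies $U_t$ with the new disk. So $\Sigma_t$ is $\D$ with a Beltrami coefficient which has fixed compact support, is real analytic in $t$, and vanishes for $t=0$. The normalized solutions $h_t:\overline\D\to\overline\D$ depend real analytically on $t$ \cite{AB}, and by reflection they are holomorphic near $\partial\D$. Let $X_t$ be the harmonic extension of $X\circ h_t^{-1}|_{\partial\D}$. Then $\cD(X_t)\le\cD(Y_t)$.
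\end{proof}

\begin{example}
Let $m=2$ and $F^3=s^4+s^5$. This branch point is exceptional. Here $k=5$, and the energy drops by a multiple of $t^{10}$.
\end{example}

\subsection{Moving a boundary branch point} \label{ss:move}

From now on the branch point lies on the boundary. Put $\omega=e^{2\pi i/m}$ and $H_r=\{|\zeta|<r,\ \im\zeta>0\}$, with $r$ small and fixed. The sectors $0<\arg s<\pi/m$ and $2\pi/m<\arg s<3\pi/m$ give two sheets over $H_r$:
\[
X_+(\zeta)=X|_{s=\zeta^{1/m}},\qquad X_-(\zeta)=X|_{s=\omega\zeta^{1/m}}.
\]

\begin{definition}[Regluing]
Let $\ell\subset H_r\cup\{0\}$ be a simple $C^1$ arc from $0$ to a point $v$, transverse to $\R$ at $0$. Cut both sheets along $\ell$ and reglue them crosswise. We denote the resulting bordered Riemann surface by $\Sigma_\ell$. An $H^1$ function on a domain slit along $\ell$ is \emph{twisted} if its traces on the two banks of $\ell$ are opposite.
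\end{definition}

The cuts split the branch point into three corners. After regluing, the outer two form a boundary point and the middle one closes up to an interior point. The two points over $v$ merge into one. The Euler characteristic and the boundary circle are unchanged, so $\Sigma_\ell$ is a disk, and $X$ maps $\partial\Sigma_\ell$ homeomorphically onto $\Gamma$. If $u$ is an ordinary function and $\phi$ is twisted, then $u+\phi$ and $u-\phi$ on the two sheets fit together on $\Sigma_\ell$.

\begin{lemma} \label{l:move}
There is a conformal identification $y$ of $\Sigma_\ell$ with the upper half-plane such that, as $\ell$ shrinks to $0$, the following hold.
\begin{enumerate}
\item $y\to z$ locally uniformly away from $z=0$.
\item $X|_{\partial\Sigma_\ell}$, as a function of $y$, converges to $X|_{\partial\D}$ in $C^L$.
\item On the two sheets over $\{|\arg\zeta-\frac\pi2|\le\frac\pi3\}$, for $\zeta$ near $0$,
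\[
\im y\ge C^{-1}|\zeta|,\qquad |dy/d\zeta|^2\le C\,|\zeta|^{-2}\,|\zeta-v|^{-1},
\]
with $C$ independent of $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The double of $\Sigma_\ell$ is a sphere which contains $\{\delta<|z|\le\infty\}$ conformally, with $\delta\to0$. Let $y=z+O(1/z)$ be its coordinate normalized at infinity. By uniqueness $y$ is real on $\partial\Sigma_\ell$. The area theorem for univalent functions gives (1) on $\widehat\C\setminus\{0\}$.

On a fixed disk about $y=0$ we have $\zeta=f_\ell(y)$, with $f_\ell$ holomorphic and real on $\R$. By (1) and the maximum principle, $f_\ell$ converges uniformly to the polynomial $\zeta(y)$. Near $0$ the boundary map is $\beta\circ f_\ell$. So (2) follows from Lemma \ref{l:normal} near $0$, and from (1) elsewhere.

The first bound in (3) follows from $|\im f_\ell(y)|\le C\im y$. For the second, note that $y$ is uniformly bounded on the double cover of $H_r$ branched at $v$. If $|\zeta-v|\ge|\zeta|/10$, apply Cauchy's estimate on a disk of radius $|\zeta|/20$. Otherwise apply it in the coordinate $\sqrt{\zeta-v}$, on a disk of radius comparable to $|\zeta|^{1/2}$.
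\end{proof}

\begin{proposition} \label{p:finite}
If $X$ has a boundary branch point with $k<\infty$, then $X$ is $n$-reducible for every $n$.
\end{proposition}

\begin{proof}
Take $L\ge n$. By Lemma \ref{l:normal},
\[
W:=\tfrac12(X_+-X_-)=w_0\,e_3+\rho,\qquad w_0=\tfrac12\re\big(a(1-\omega^k)\zeta^\nu\big)\not\equiv0,
\]
where $|\rho|+|\zeta||\nabla\rho|=O(|\zeta|^{\nu+1/m})$. Since $\nu>1$, the function $w_0$ vanishes on a ray in the open upper half-plane. Let $\ell$ be the initial segment of length $\frac12$ of this ray. Then $w_0$ is twisted along $\ell$.

In a small disk about the midpoint of $\ell$, a change of sign on one side identifies twisted functions with ordinary ones. It turns $w_0$ into $\pm|w_0|$, which is not harmonic. Harmonic replacement in this disk gives a twisted $w_1$ with
\[
\int_{H_1}|\nabla w_1|^2<\int_{H_1}|\nabla w_0|^2.
\]

Choose a cutoff $\chi$ with $\chi=0$ on $\ell$, $\chi=1$ on $\partial H_1\setminus\{0\}$ and $|\nabla\chi|\le C/|\zeta|$. On $H_t$ define
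\[
\widetilde W(\zeta)=t^\nu w_1(\zeta/t)\,e_3+\chi(\zeta/t)\rho(\zeta).
\]
This is twisted along $t\ell$ and equals $W$ on $\partial H_t$. Moreover
\[
\int_{H_t}\big(|\nabla\widetilde W|^2-|\nabla W|^2\big)=t^{2\nu}\Big(\int_{H_1}\big(|\nabla w_1|^2-|\nabla w_0|^2\big)+O(t^{1/m})\Big),
\]
which is negative for small $t$. Define $Y_t$ on $\Sigma_{t\ell}$ as $\frac12(X_++X_-)\pm\widetilde W$ on the two sheets over $H_t$, and as $X$ elsewhere. The parallelogram law gives $\cD(Y_t)<\cD(X)$. Now let $t\to0$ and use Lemma \ref{l:move}(2).
\end{proof}

\section{Infinite contact and Harnack's inequality} \label{s:flat}

\subsection{The energy as a function of the branch point}

We begin with a linear problem in a plane with complex coordinate $\xi$. Fix an integer $K\ge2$ and put $\alpha=\pi/(6K)$. Let $S_R$ be the interior of the convex hull of $0$ and the disk $|\xi-iR|\le R\sin\alpha$. Near $0$ it is a sector of half-angle $\alpha$. Put
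\[
S_R'=\{\,0<|\xi|<R/4,\ |\arg\xi-\tfrac\pi2|<\alpha/2\,\}.
\]

\begin{proposition} \label{p:harnack}
Let $\sigma$ be smooth and positive near $0$. Let $w\in C^\infty(\overline{S_{R_0}})$ solve $\dv(\sigma\nabla w)=0$ and vanish to infinite order at $0$. Assume that $w\not\equiv0$ on every $S_R$.

Then for every small $R$ there are $v\in S_R'$ and a function $\phi$ on $S_R$, twisted along the segment $[0,v]$ and equal to $w$ on $\partial S_R$, such that
\[
\int_{S_R}\sigma|\nabla\phi|^2<\int_{S_R}\sigma|\nabla w|^2
\]
and, with $C$ independent of $R$ and $v$,
\begin{equation} \label{e:grad}
|\phi|\le|\xi|^K,\qquad|\nabla\phi|\le C\,|\xi|^{K-1}|\xi-v|^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
For $v\in S_R'$ let $\phi_v$ minimize $\int\sigma|\nabla\phi|^2$ among twisted functions with boundary values $w$, and set
\[
E(v)=\int_{S_R}\sigma|\nabla\phi_v|^2-\int_{S_R}\sigma|\nabla w|^2.
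\]
Twisted functions are the odd functions on the double cover of $S_R$ branched at $v$. On this cover $\phi_v$ solves $\dv(\sigma\nabla\phi_v)=0$. In particular it is smooth in the coordinate $\eta=\sqrt{\xi-v}$.

\smallskip
\emph{Step 1: upper bounds.} Take a cutoff $\chi$ with $|\nabla\chi|\le C/|\xi|$ which is $0$ on $[0,v]$, and is $1$ on $\partial S_R\setminus\{0\}$ and for $|\xi|\ge2|v|$. Then $\chi w$ is admissible, so
\begin{equation} \label{e:flat}
E(v)\le C_N|v|^N\qquad\text{for every }N.
\end{equation}

The function $b=|\xi|^K\cos\big(2K(\arg\xi-\frac\pi2)\big)$ satisfies $\frac12|\xi|^K\le b\le|\xi|^K$ and $\Delta b=-3K^2b/|\xi|^2$ on $S_R$. For small $R$ it is therefore a supersolution, and $|w|\le b$. The maximum principle on the double cover gives $|\phi_v|\le b$.

Away from $0$ the boundary of $S_R$ is $C^{1,1}$, with curvature at most $C/|\xi|$. Rescaled interior and boundary gradient estimates \cite[\S 8.11]{GT} give $|\nabla\phi_v|\le C|\xi|^{K-1}$ where $|\xi-v|\ge\alpha|v|/10$. In the remaining disk we apply the interior estimate in the coordinate $\eta$. This proves \eqref{e:grad} for every $\phi_v$. It remains to find $v$ with $E(v)<0$.

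\smallskip
\emph{Step 2: the first derivative of $E$.} Fix $v_0\in S_R'$ and dilate so that $|v_0|=1$. Energies are unchanged, and $\sigma$ keeps uniform smooth bounds. Let $B$ be the disk of radius $\alpha/4$ about $v_0$. Now let $\chi\in C_c^\infty(B)$ be a standard cutoff equal to $1$ near $v_0$.

The diffeomorphisms $\xi\mapsto\xi+(v-v_0)\chi(\xi)$ pull the problems for $v$ near $v_0$ back to one fixed affine space. The resulting coercive quadratic forms depend smoothly on $v$. Hence $E$ is smooth, and by elliptic regularity $\phi_v(v+\eta^2)$ is smooth in $(v,\eta)$.

Put $\psi_v=\sqrt\sigma\,\phi_v$ and $q=\Delta\sqrt\sigma/\sqrt\sigma$. Then $\psi_v$ is odd in $\eta$ and $\Delta_\eta\psi_v=4|\eta|^2q\,\psi_v$. Thus
\begin{equation} \label{e:exp}
\psi_v=\re\big(c(v)\,\eta+c_3(v)\,\eta^3\big)+O(|\eta|^5),
\end{equation}
with $c$ and $c_3$ smooth in $v$.

Let a dot denote the derivative at $v_0$ in a direction $\dot v$ with $|\dot v|=1$, and put $V=\chi\dot v$. By minimality, $\dot E$ is the derivative of the pulled back form evaluated at $\phi=\phi_{v_0}$. Away from $v_0$ its integrand is the divergence of
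\[
\sigma\big(|\nabla\phi|^2V-2(V\cdot\nabla\phi)\nabla\phi\big).
\]
By \eqref{e:exp}, $\sigma(\partial_\xi\phi)^2=c^2/(16(\xi-v_0))+O(1)$. The flux through a shrinking circle about $v_0$ gives $\dot E=\frac\pi2\re(c^2\dot v)$, that is,
\begin{equation} \label{e:dE}
\partial E/\partial v=\tfrac\pi4\,c^2.
\end{equation}

\smallskip
\emph{Step 3: the Laplacian of $E$.} Let $\dot\psi$ be the derivative of $\psi_v$ at fixed $\xi$, and set
\[
Z=\dot\psi+\chi\re\frac{c\dot v}{2\eta}.
\]
Since $\dot\eta=-\dot v/(2\eta)$, the expansion \eqref{e:exp} gives
\[
Z=\re\big((\dot c-\tfrac32c_3\dot v)\,\eta\big)+O(|\eta|^3).
\]
The function $Z$ is twisted, lies in $H^1$ and vanishes on the boundary. As $\dot\psi$ solves the homogeneous equation away from $v_0$, the function $(\Delta_\xi-q)Z$ is supported in $B$ and bounded by $C|c|/|\eta|$. Testing with $Z$ gives
\[
\int\sigma\,|\nabla(Z/\sqrt\sigma)|^2\le C|c|\,\|Z\|_{L^2(B)}.
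\]
Odd functions of $\eta$ have mean zero on the disk over $B$, so Poincar\'e's inequality applies there. Hence the left side is at most $C|c|^2$, and $Z$ has $L^2$ norm at most $C|c|$ on that disk.

In the coordinate $\eta$ the equation reads $\Delta_\eta Z=4|\eta|^2qZ+O(|c|)$. The interior gradient estimate at $\eta=0$ yields
\[
|\dot c-\tfrac32c_3\dot v|\le C|c|.
\]
The term $c_3\dot v$ is complex linear in $\dot v$. Therefore $|\partial c/\partial\bar v|\le C|c|$. By \eqref{e:dE}, and after undoing the dilation,
\begin{equation} \label{e:lap}
|\Delta E|\le\frac C{|v|}\,|\nabla E|\qquad\text{on }S_R'.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Suppose that $E\ge0$ on $S_R'$. By \eqref{e:lap}, $E$ solves $\Delta E=\mathbf b\cdot\nabla E$ with a measurable drift satisfying $|\mathbf b|\le C/|v|$. Harnack's inequality \cite[Theorem 8.20]{GT} gives $E(it)\le C_0E(it/2)$ for all small $t>0$, with $C_0$ independent of $t$. Iterating and using \eqref{e:flat} with $2^N>C_0$, we find $E(it)=0$. By Harnack's inequality again, $E\equiv0$.

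Then $c\equiv0$ by \eqref{e:dE}, and Step 3 gives $\dot\psi=Z=0$. So the single-valued function $\phi_v^2$ does not depend on $v$. As $\phi_v(v)=0$, it vanishes on all of $S_R'$. Unique continuation gives $\phi_v\equiv0$. Hence $w=0$ on $\partial S_R$, and so on $S_R$, a contradiction.
\end{proof}

\begin{remark}
Twisted functions are equivalent to real states of an Aharonov--Bohm operator with half-integer flux. The link between the derivative of the energy in the pole and the coefficient $c$, expressed here by \eqref{e:dE}, is known in that setting; see Noris--Terracini \cite{NT}. What we need in addition is \eqref{e:lap}.
\end{remark}

\subsection{The area of two graphs}

Proposition \ref{p:harnack} gives no lower bound for the gain in energy. So the passage to area must be made without error terms. The two graphs of $u\pm w$ have total area density $G(\nabla u,\nabla w)$, where
\[
G(p,a)=\sqrt{1+|p+a|^2}+\sqrt{1+|p-a|^2}.
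\]

\begin{lemma} \label{l:majorant}
For small $p,b\in\R^2$ there is a quadratic form $Q_{p,b}$, smooth in $(p,b)$ and with $Q_{0,0}(a)=|a|^2$, such that
\[
G(p,a)-G(p,b)\le Q_{p,b}(a)-Q_{p,b}(b)\qquad\text{for all }a\in\R^2.
\]
In particular $G(p,\cdot)$ and $Q_{p,b}$ have the same gradient at $b$.
\end{lemma}

\begin{proof}
Squaring shows that $G(p,a)=g_p(a\otimes a)$, where
\[
g_p(M)=\Big(2T+2\sqrt{T^2-4\,p\cdot Mp}\Big)^{1/2},\qquad T=1+|p|^2+\tr M.
\]
This is smooth in $(p,M)$ for positive semidefinite $M$, and $g_0(M)=2\sqrt{1+\tr M}$. Define
\[
Q_{p,b}(a)=dg_p|_{b\otimes b}(a\otimes a)+\det(a,b)^2.
\]

Suppose $|a|\le1$. The matrix $N=a\otimes a-b\otimes b$ satisfies
\[
|N|^2=(\tr N)^2+2\det(a,b)^2.
\]
On $\{M\ge0,\ \tr M\le1\}$ we have $g_p\to g_0$ in $C^2$ as $p\to0$. So Taylor's formula gives, for small $p$,
\[
g_p(a\otimes a)-g_p(b\otimes b)-dg_p|_{b\otimes b}(N)\le-\tfrac1{12}(\tr N)^2+o(1)|N|^2\le\det(a,b)^2.
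\]
This is the required inequality.

Suppose $|a|\ge1$. For $p=b=0$ the right side of the required inequality exceeds the left by at least $|a|^2/6$. Both sides change by $o(1)|a|^2$ as $(p,b)\to0$, so it persists.
\end{proof}

\subsection{Conformal structures}

To pass from area to energy we reparametrize almost conformally, as in Morrey's lemma, and we must control the effect on the boundary values. The following is a variant of known estimates for asymptotically conformal maps (cf.~\cite{Dy}). It needs no uniform bound on the distortion. In this subsection $z$ is the standard coordinate of $\D$.

For a map $Y$ of rank two almost everywhere put
\[
\delta_Y=\frac{|\nabla Y|^2}{2|\partial_1Y\times\partial_2Y|}-1\ \ge0.
\]
This function does not depend on the choice of conformal coordinate.

\begin{lemma} \label{l:weld}
Let $Y\in C^0(\overline\D)\cap H^1$ have rank two almost everywhere and be conformal for $|z|<\frac12$. Suppose that
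\[
\varepsilon^2:=\int_\D\delta_Y\,(1-|z|)^{-2n-4}\le1.
\]
Then for every $A>\cA(Y)$ there is a quasiconformal homeomorphism $h$ of $\overline\D$ with
\[
\cD(Y\circ h^{-1})<A,\qquad\|h-\mathrm{id}\|_{C^n(\partial\D)}\le C_n\varepsilon.
\]
\end{lemma}

\begin{proof}
The metric induced by $Y$ is a multiple of $|dz+\mu\,d\bar z|^2$, where $\delta_Y=2|\mu|^2/(1-|\mu|^2)$. For $0<\tau<1$ let $h$ be a quasiconformal self-map of $\overline\D$ with Beltrami coefficient $\tau\mu$ and $h(0)=0$. As $\tau$ increases to $1$, the energy density of $Y$ in this conformal structure decreases to the area density. By dominated convergence we can fix $\tau$ with $\cD(Y\circ h^{-1})<A$.

The function $g=\log(h/z)$ is single-valued, continuous and in $H^1$. It is holomorphic for $|z|<\frac12$ and imaginary on $\partial\D$. After rotating $h$, its mean over $\partial\D$ is zero. The Jacobian of $\log h$ is
\[
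J=|\partial g+1/z|^2-|\bar\partial g|^2,\qquad\text{and}\qquad|\bar\partial g|^2\le\delta_YJ.
\]

Let $\Omega=\{\frac12<|z|<1\}$ and $I=\int_\Omega J$. Since $\re g\in H_0^1$, the integral of $|\partial g|^2-|\bar\partial g|^2$ over $\D$ is zero. Its integral over $\Omega$ is therefore at most zero. Also $z\partial g-\bar z\bar\partial g$ has mean zero on circles about $0$. Expanding $J$ gives
\[
I\le2\pi\log2+4\int_\Omega|\bar\partial g|\le2\pi\log2+4\varepsilon\sqrt I.
\]
So $I$ is bounded by an absolute constant.

For $j\ge1$ the Fourier coefficients of $g|_{\partial\D}$ now satisfy
\[
|\hat g(j)|=|\hat g(-j)|=\frac1\pi\Big|\int_\Omega z^{j-1}\bar\partial g\Big|\le\frac{C_n}{j^{n+2}}\int_\Omega\frac{|\bar\partial g|}{(1-|z|)^{n+2}}\le\frac{C_n\,\varepsilon\sqrt I}{j^{n+2}}.
\]
Thus $\|g\|_{C^n(\partial\D)}\le C_n\varepsilon$, and $h=ze^g$.
\end{proof}

\subsection{Completion of the proof}

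\begin{proposition} \label{p:infinite}
If $X$ has a boundary branch point with $k=\infty$, then $X$ is $n$-reducible for every $n$.
\end{proposition}

\begin{proof}
Let $V_\theta$ denote the closed sector of half-angle $\theta$ about the positive imaginary axis. We work near $0$ throughout.

Since $k=\infty$, the sheets $X_\pm$ are of class $C^L$ on $V_{\pi/3}$ and have the same Taylor polynomial of degree $L$ at $0$. Their horizontal projections $\pi_\pm=X_\pm^1+iX_\pm^2$ satisfy $d\pi_\pm=\mathrm{id}+O(|\zeta|)$. So the sheets contain the graphs of functions $u_\pm$ over $V_{\pi/4}$. These functions do not depend on $L$. Hence they are smooth, and
\[
u_\pm=u\pm w,\qquad\text{with $w$ vanishing to infinite order at }0.
\]
From now on fix $L=K=2n+7$.

Put $Q=Q_{\nabla u,\nabla w}$. Subtracting the minimal surface equations of $u_+$ and $u_-$ gives $\dv\big(\nabla_aG(\nabla u,\nabla w)\big)=0$. By Lemma \ref{l:majorant}, $w$ therefore solves the Euler--Lagrange equation of the quadratic functional $\int Q(\nabla\phi)$. Extend $Q$ smoothly to a neighborhood of $0$. Choose an isothermal coordinate $\xi$ for it, tangent to the identity at $0$. The functional becomes $\int\sigma|\nabla_\xi\phi|^2$ with $\sigma=\sqrt{\det Q}$. We regard $S_R$ as a subset of the horizontal plane by means of $\xi$.

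Suppose that $w\equiv0$ on some $S_R$. Then $X_+=X_-\circ(\pi_-^{-1}\pi_+)$ on $\pi_+^{-1}(S_R)$. The map $\pi_-^{-1}\pi_+$ is conformal and preserves orientation, so it is holomorphic. The values of $F$ at corresponding points differ by a constant, and letting $\zeta\to0$ shows that the constant is zero. This contradicts Lemma \ref{l:false}. So Proposition \ref{p:harnack} applies, and gives a slit and a twisted function $\phi$ for every small $R$. Extend $\phi$ by $w$ outside $S_R$. Let $\ell$ be the preimage of the slit under $\pi_+$, and let $v$ now denote the tip of $\ell$.

Choose a cutoff $\chi(\zeta)$ supported in $V_{\pi/6}\cap\{|\zeta|\le3R\}$, equal to $1$ on $\pi_+^{-1}(S_R)$, with $|\nabla\chi|\le C/|\zeta|$. Put
\[
\tilde\pi_+=\pi_+,\qquad\tilde\pi_-=\pi_-+\chi\,(\pi_+-\pi_-).
\]
Then $|d\tilde\pi_--d\pi_-|\le C|\zeta|^{K-1}$, so $\tilde\pi_-$ is a diffeomorphism with the same image as $\pi_-$. Define $Y_R$ on $\Sigma_\ell$ by
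\[
Y_R=\big(\tilde\pi_\pm,\ (u\pm\phi)\circ\tilde\pi_\pm\big)
\]
on the two sheets over $V_{\pi/6}\cap\{|\zeta|\le3R\}$, and by $Y_R=X$ elsewhere. Near $\ell$ we have $\tilde\pi_+=\tilde\pi_-$, so $Y_R$ is continuous, lies in $H^1$ and spans $\Gamma$. By Lemma \ref{l:majorant},
\begin{align*}
\cA(Y_R)-\cA(X)&=\int_{S_R}\big(G(\nabla u,\nabla\phi)-G(\nabla u,\nabla w)\big)\\
&\le\int_{S_R}\big(Q(\nabla\phi)-Q(\nabla w)\big)<0.
\end{align*}

It remains to estimate the distortion. By \eqref{e:grad}, on the modified part
\[
|\nabla_\zeta Y_R-\nabla_\zeta X_\pm|\le e:=C|\zeta|^{K-1}|\zeta-v|^{-1/2}.
\]
We claim that $\delta_{Y_R}\le Ce$. For small $e$ this holds because $X_\pm$ is conformal, with conformal factor close to $1$. Otherwise it follows from $|\partial_1Y_R\times\partial_2Y_R|\ge C^{-1}|\nabla Y_R|$, which holds because $d\tilde\pi_\pm$ is close to the identity.

Off the modified part $\delta_{Y_R}=0$. Lemma \ref{l:move}(3) and $K=2n+7$ now give
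\[
\int_{\Sigma_\ell}\delta_{Y_R}\,(\im y)^{-2n-4}\,dA_y\le C\int_{|\zeta|\le3R}|\zeta-v|^{-3/2}\,dA_\zeta\le CR^{1/2}.
\]
By Lemma \ref{l:move}(1) the modified part shrinks to the boundary point $y=0$ as $R\to0$. Passing from the half-plane to $\D$, we may apply Lemma \ref{l:weld} with $A=\cA(X)$ and $\varepsilon=O(R^{1/4})$. We obtain $h_R$ with $\cD(Y_R\circ h_R^{-1})<\cD(X)$ and $h_R\to\mathrm{id}$ in $C^n(\partial\D)$. By Lemma \ref{l:move}(2) the boundary values of $Y_R\circ h_R^{-1}$ converge to those of $X$ in $C^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For an interior branch point apply Theorem \ref{t:interior}. For a boundary branch point combine Proposition \ref{p:finite} or Proposition \ref{p:infinite} with Lemma \ref{l:reduce}.
\end{proof}

\begin{remark}
Weak minimality cannot be relaxed to nonnegativity of the Jacobi operator. The disks of Luo--Wan \cite{LW} span a smooth Jordan curve, have nonnegative Jacobi operator and have a boundary branch point. By Theorem \ref{t:main} none of them is a weak relative minimum. The restriction to $\R^3$ is also needed, since $z\mapsto(z^2,z^3)$ minimizes area in $\C^2$.
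\end{remark}

A limit of relative minima need not be a relative minimum. So Theorem \ref{t:main} does not prevent such disks from converging to a branched one, and it leaves open the finiteness problem discussed in \cite{Be2}:
\medskip

\centerline{\emph{Can a real analytic Jordan curve bound infinitely many relative minima?}}

\end{document}
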